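\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{reftheorem}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\act}{\curvearrowright}
\newcommand{\nbhd}[1]{\overline{\mathcal{B}}_{#1}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Comp}{Comp}

\title{Growth Tightness of CAT(0) Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a group $G$ act properly and cocompactly on a proper CAT(0) space. We prove that a quotient $G/N$ has the same growth exponent as $G$ if and only if $N$ is virtually abelian. In particular, every such action on a geodesically complete space without Euclidean factor is growth tight. No rank 1 isometry is assumed. For irreducible spaces this conclusion was predicted by the Rank Rigidity Conjecture, and for reducible spaces it answers a question raised by Arzhantseva, Cashen, and Tao. The growth gap is explicit, and it extends to confined subgroups and to many non-cocompact actions. We also determine which CAT(0) groups are growth tight for all of their geometric actions. If the space is geodesically complete, irreducible, and not a point or a line, then $G$ is growth tight with respect to every finite generating set. The proofs use a monotonicity property of the Poincar\'e series of a single coset in place of a Ping-Pong argument.
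\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Suppose that a group $G$ acts isometrically and properly discontinuously on a proper geodesic space $\X$. Following Arzhantseva, Cashen, and Tao \cite{ACT}, we call $\X$ a \emph{$G$--space}. Choose $o\in\X$ and put $|g|:=d(o,go)$. The \emph{growth exponent} of $A\subset G$ is
\[
\delta_A:=\limsup_{r\to\infty}\frac1r\log\#\{g\in A\mid |g|\leqslant r\}.
\]
For a subgroup $H$, give each coset $Hg$ the length of its shortest element, and define $\delta_{H\backslash G}$ by the same formula. For a normal subgroup $N$ we write $\delta_{G/N}$.

\begin{definition}
The action $G\act\X$ is \emph{growth tight} if no infinite normal subgroup $N$ satisfies $\delta_{G/N}=\delta_G$.
\end{definition}

The notion goes back to Grigorchuk and de la Harpe \cite{GH}, who considered Cayley graphs. It was established for hyperbolic groups by Arzhantseva and Lysenok \cite{AL}, for free products and negatively curved manifolds by Sambusetti \cite{Sam02,Sam08}, and for cocompact actions with a strongly contracting element in \cite{ACT} and by Yang \cite{Yan14}. Cashen and Tao \cite{CT} treated certain products of such actions. Recently Ding and Yang \cite{DY26} proved growth tightness for every Cayley graph of a finitely generated acylindrically hyperbolic group.

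Each of these results rests on an element that behaves like an isometry of a hyperbolic space. In the CAT(0) setting such an element is a rank 1 isometry. Our first theorem shows that non-positive curvature alone is enough.

\begin{reftheorem}[Theorem~\ref{thm:main}]
Let $\X$ be a cocompact CAT(0) $G$--space, and let $N$ be a normal subgroup of $G$. Then $\delta_{G/N}=\delta_G$ if and only if $N$ is virtually abelian. In particular, if $\X$ is geodesically complete and has no Euclidean factor, then $G\act\X$ is growth tight.
\end{reftheorem}

Thus a normal cover of a compact, non-positively curved space has the full volume entropy of the universal cover exactly when its fundamental group is amenable. This resembles Kesten's theorem on spectral radii \cite{Kes} and its Riemannian counterpart due to Polymerakis \cite{Pol}. Those theorems need no curvature hypothesis. Ours does, since the standard word metric on $F_2\times F_2$ is not growth tight \cite{GH}.

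Neither normality nor cocompactness is essential. A \emph{conjugate limit} of $H<G$ is a subgroup in the closure of the conjugacy class of $H$ in $\{0,1\}^G$. The next result uses the two conditions on distortion considered in \cite{ACT}, which we recall in Section~\ref{sec:growth}.

\begin{reftheorem}[Theorem~\ref{thm:gap}]
Let $\X$ be a CAT(0) $G$--space that is quasi-convex or has a complementary growth gap. If no conjugate limit of $H<G$ is amenable, then $\delta_{H\backslash G}<\delta_G$.
\end{reftheorem}

This applies to confined subgroups, see Corollary~\ref{cor:confined}. For actions with a strongly contracting element, the corresponding result is due to Ding and Yang \cite{DY24}. Theorem~\ref{thm:explicit} gives an explicit lower bound for the gap.

\subsection{Invariance}
Growth tightness depends on the $G$--space, so the theorems above say nothing about word metrics. A second argument handles all of them at once.

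\begin{reftheorem}[Corollary~\ref{cor:irreducible}]
Suppose $G$ acts properly and cocompactly on a proper, geodesically complete, irreducible CAT(0) space other than a point or a line. Then the action of $G$ on every quasi-convex $G$--space is growth tight. In particular, $G$ is growth tight with respect to every finite generating set.
\end{reftheorem}

This is a case of a criterion that covers every CAT(0) group.

\begin{reftheorem}[Theorem~\ref{thm:criterion}]
Let $G$ be a CAT(0) group that is not virtually abelian, and let $N$ be a normal subgroup. Then $\delta_{G/N}<\delta_G$ for every cocompact $G$--space if and only if some finite subset of $N$ has virtually abelian centralizer in $G$.
\end{reftheorem}

The centralizer of $N$ itself does not decide the matter. In Section~\ref{sec:example} we exhibit a CAT(0) group that has a non growth tight Cayley graph, although all of its non-trivial normal subgroups have trivial centralizer.

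\subsection{The Rank Rigidity Conjecture}
Let $\X$ be a cocompact, geodesically complete, irreducible CAT(0) $G$--space. The conjecture \cite{BB} predicts that either $G$ contains a rank 1 isometry, or $\X$ is a higher rank symmetric space or Euclidean building. It was observed in \cite[Section~0.3]{ACT} that growth tightness of $G\act\X$ would follow from this conjecture and a normal subgroup theorem for buildings. Normal subgroup theorems are due to Margulis \cite{Mar} in the algebraic case and to L\'ecureux and Witzel \cite{LW} for two-dimensional buildings. To our knowledge the conjecture is still open in general. We do not prove it. Our theorems establish its predicted consequence unconditionally, for the CAT(0) metric and for all word metrics.

The same section of \cite{ACT} leaves open when a reducible space gives a growth tight action. The results of \cite{CT} concern product actions of product groups, whereas a lattice in a product can be far from splitting and still have many normal subgroups \cite{Wis}. Theorem~\ref{thm:main} settles the cocompact reducible case completely.

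\subsection{Outline of the Proof of the Main Theorems}
The usual strategy, due to Sambusetti, embeds a free product set in $G$, and uses contraction to prove injectivity. We proceed differently.
\begin{enumerate}
\item Group the terms of the Poincar\'e series of $G$ by cosets of $N$. If $\delta_{G/N}=\delta_G$, then many cosets contribute only subexponentially more than their shortest element does.
\item Move the basepoint along a geodesic towards that shortest element. The normalized series of the coset decreases monotonically, see Lemma~\ref{lem:monotone}. So it is nearly constant on most long subsegments.
\item The terms of this series define a probability measure on $N$. In a CAT(0) space, on such a subsegment, the measure is nearly $N$--invariant, see Proposition~\ref{prop:drop}. Hence $N$ is amenable.
\item In an arbitrary metric the measure is only quasi-invariant, but it hardly changes along the geodesic. Averaging gives a stationary path in $G$ together with an $N$--quasi-invariant measure on the boundary of a CAT(0) space, see Proposition~\ref{prop:measure}. The ergodic theorem confines this measure to a proper part of the boundary. This contradicts the geometric density of normal subgroups proved by Caprace and Monod \cite{CM}.
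\end{enumerate}

The measures in (3) come from Patterson's construction \cite{Pat}, applied to one coset. Conformal densities have been used to study normal and confined subgroups in negative curvature, for example in \cite{Rob,Cou,CGYZ}. Step (4) is in the spirit of Furstenberg's work on Lyapunov exponents \cite{Fur}. Part~\ref{part:cat} contains steps (1)--(3), and Part~\ref{part:all} contains step (4).

\part{CAT(0) Metrics}\label{part:cat}

\section{Preliminaries}

\subsection{Poincar\'e Series and Growth}\label{sec:growth}
For $A\subset G$ and $s>0$ let $\Theta_A(s):=\sum_{g\in A}e^{-s|g|}$. This is finite if $s>\delta_A$ and infinite if $s<\delta_A$. We set $\delta_\emptyset:=0$. The exponent of a finite union is the largest of the exponents of its members.

A \emph{minimal section} for $H<G$ is a set $\bar G$ consisting of one shortest element from each coset $Hg$. Thus $\delta_{\bar G}=\delta_{H\backslash G}$.

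Write $\nbhd{Q}(\cdot)$ for the closed $Q$--neighborhood. A $G$--space is \emph{$Q$--quasi-convex} if each point of $Go$ is joined to $o$ by a geodesic in $\nbhd{Q}(Go)$. Cocompact $G$--spaces are quasi-convex. In a quasi-convex $G$--space, sampling such a geodesic at integer times writes $g$ as a product of at most $|g|+1$ elements of a fixed finite set. So $G$ is finitely generated and $|\cdot|$ is coarsely comparable to word length. In particular, $\delta_G$ is finite, and it is positive if $G$ is non-amenable.

Let $\Comp_Q$ be the set of $g\in G$ such that some geodesic from $\nbhd{Q}(o)$ to $\nbhd{Q}(go)$ has interior disjoint from $\nbhd{Q}(Go)$. The $G$--space has a \emph{complementary growth gap} if $\delta_{\Comp_Q}<\delta_G$ for some $Q$, cf.\ \cite{ACT,Yan19}.

\subsection{Amenability}
For probability measures, $\|\mu-\nu\|:=\sup_B|\mu(B)-\nu(B)|$ is the total variation distance. On a countable set it equals $\sum(\mu-\nu)^+$. Note that
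\begin{equation}\label{eq:tv}
\mu\geqslant\lambda\nu\quad\Longrightarrow\quad\|\mu-\nu\|\leqslant1-\lambda .
\end{equation}
By Reiter's criterion, a countable group $K$ is non-amenable if and only if there are a finite $F\subset K$ and $\kappa>0$ such that $\max_{k\in F}\|k\nu-\nu\|\geqslant\kappa$ for every probability measure $\nu$ on $K$.

\begin{definition}
Let $H<G$ and $R,\kappa>0$. A point $x$ of a $G$--space is \emph{$(R,\kappa)$--expanding} for $H$ if for every probability measure $\nu$ on $H$ there is $k\in H$ with $d(x,kx)\leqslant R$ and $\|k\nu-\nu\|\geqslant\kappa$.
\end{definition}

\begin{lemma}\label{lem:expanding}
If no conjugate limit of $H$ is amenable, then for every $Q$ there are $R,\kappa>0$ such that all points of $\nbhd{Q}(Go)$ are $(R,\kappa)$--expanding for $H$.
\end{lemma}

\begin{proof}
For each conjugate limit $K$ choose $F_K$ and $\kappa_K$ as in Reiter's criterion. The same inequality holds for probability measures on $G$, as one sees by pushing forward under a $K$--equivariant map $G\to K$. Containing $F_K$ is an open condition on subgroups. By compactness, there are finitely many $K$ such that every conjugate of $H$ contains one of the sets $F_K$. Let $R_0>0$ bound $|k|$ on these sets, and let $\kappa$ be the least of the corresponding $\kappa_K$.

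Let $d(x,go)\leqslant Q$, and let $\nu$ be a probability measure on $H$. There is $k\in g^{-1}Hg$ with $|k|\leqslant R_0$ and $\|kg^{-1}\nu-g^{-1}\nu\|\geqslant\kappa$. Then $gkg^{-1}\in H$ moves $x$ by at most $R_0+2Q$ and moves $\nu$ by at least $\kappa$.
\end{proof}

\subsection{CAT(0) Spaces}
Our general reference is \cite{BH}. A \emph{CAT(0) group} is a group $G$ that admits a cocompact CAT(0) $G$--space. An action is \emph{minimal} if it leaves no proper, non-empty, closed convex subset invariant. A cocompact action on a geodesically complete CAT(0) space is minimal \cite[II.6.20]{BH}.

\begin{theorem}[Adams--Ballmann \cite{AB}]\label{thm:AB}
An amenable group of isometries of a proper CAT(0) space fixes a point at infinity or preserves a flat. Every amenable subgroup of a CAT(0) group is virtually abelian.
\end{theorem}

Abelian subgroups of a CAT(0) group are finitely generated \cite[II.7.6]{BH}, and they are quasi-isometrically embedded by the Flat Torus Theorem \cite[II.7.1]{BH}.

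\section{The Poincar\'e Series of a Coset}\label{sec:coset}

No curvature assumption is made in this section. Fix a $G$--space, a subgroup $H$, a minimal section $\bar G$, and a number $s>\delta_G$. For $g\in\bar G$ define
\[
W_s(g):=\sum_{h\in H}e^{-s(|hg|-|g|)}.
\]
Grouping terms by cosets gives
\begin{equation}\label{eq:regroup}
\sum_{g\in\bar G}W_s(g)\,e^{-s|g|}=\Theta_G(s)<\infty .
\end{equation}

Now fix $g\in\bar G$, put $T:=|g|$, and let $t\mapsto\gamma_t$ be a geodesic from $o$ to $go$. For a point $x$, define a number $\Theta(x)$ and a probability measure $\nu_x$ on $H$ by
\[
\Theta(x):=\sum_{h\in H}e^{-s\,d(x,hgo)},\qquad \nu_x(h):=\frac{e^{-s\,d(x,hgo)}}{\Theta(x)}.
\]
For $0\leqslant t\leqslant u\leqslant T$ and $h\in H$ put
\[
w(t):=e^{s(T-t)}\Theta(\gamma_t),\qquad D_{t,u}(h):=(u-t)+d(\gamma_u,hgo)-d(\gamma_t,hgo).
\]
So $w(0)=W_s(g)$. The number $D_{t,u}(h)\geqslant0$ is the cost of a detour through $\gamma_u$ on the way from $\gamma_t$ to $hgo$.

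\begin{lemma}\label{lem:monotone}
For $k\in H$ and $0\leqslant t\leqslant u\leqslant T$:
\begin{enumerate}
\item $\Theta(kx)=\Theta(x)$ and $k\nu_x=\nu_{kx}\leqslant e^{s\,d(x,kx)}\nu_x$.
\item $w(u)/w(t)=\sum_h\nu_{\gamma_t}(h)\,e^{-sD_{t,u}(h)}$. In particular $w$ is non-increasing, and $w\geqslant1$.
\item $\|\nu_{\gamma_t}-\nu_{\gamma_u}\|\leqslant\log w(t)-\log w(u)$.
\item $d(\gamma_t,kgo)\geqslant T-t$ and $d(k\gamma_t,\gamma_u)\geqslant u-t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows by reindexing the sum and using the triangle inequality. The definitions give
\[
w(u)\,\nu_{\gamma_u}(h)=w(t)\,\nu_{\gamma_t}(h)\,e^{-sD_{t,u}(h)}.
\]
Summing over $h$ proves the formula in (2), and the term $h=1$ shows $w\geqslant1$. The same identity gives $\nu_{\gamma_t}\geqslant\frac{w(u)}{w(t)}\nu_{\gamma_u}$, so (3) follows from \eqref{eq:tv} and $1-\lambda\leqslant-\log\lambda$.

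Since $g$ is shortest in its coset, $T\leqslant|kg|\leqslant t+d(\gamma_t,kgo)$. Likewise $T\leqslant|k^{-1}g|\leqslant t+d(\gamma_t,k^{-1}\gamma_u)+(T-u)$. This proves (4).
\end{proof}

\section{Growth Gap}

Curvature enters Part~\ref{part:cat} through the following estimate. Suppose $x'$ is nearly on the way from $x$ to $y$. If a short move from $x$ brings us no closer to $x'$, then it brings us almost no closer to $y$.

\begin{lemma}\label{lem:comparison}
Let $x,x',y,z$ be points of a CAT(0) space, let $L:=d(x,x')>0$, and let $0\leqslant\epsilon\leqslant L$. Suppose that
\[
d(x,y)\geqslant L,\quad L+d(x',y)\leqslant d(x,y)+\epsilon,\quad d(x,z)\leqslant R,\quad d(z,x')\geqslant L.
\]
Then $d(z,y)\geqslant d(x,y)-\frac{R^2}{2L}-\sqrt{2\epsilon L}$.
\end{lemma}

\begin{proof}
Put $\ell:=d(x,y)$, $\tau:=L/\ell$, and $\eta:=\sqrt{2\epsilon L}$. Let $m\in[x,y]$ be at distance $L$ from $x$. For every point $p$, the CAT(0) inequality gives
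\[
d(p,m)^2\leqslant(1-\tau)\,d(p,x)^2+\tau\,d(p,y)^2-\tau(1-\tau)\ell^2 .
\]
For $p=x'$ we have $d(p,y)\leqslant\ell-L+\epsilon$, so the right side is at most $\tau\epsilon(2\ell-2L+\epsilon)\leqslant\eta^2$. Thus $d(z,m)\geqslant L-\eta$, and therefore $d(z,m)^2\geqslant L^2-2\eta L$.

Write $d(z,y)=\ell-u$, so that $|u|\leqslant R$. For $p=z$ we get
\[
d(z,m)^2\leqslant(1-\tau)R^2+L^2-2uL+\tau u^2\leqslant R^2+L^2-2uL .
\]
Comparing the two bounds gives $u\leqslant R^2/2L+\eta$.
\end{proof}

Keep the notation of Section~\ref{sec:coset}. If some point $x$ is $(R,\kappa)$--expanding for $H$, then Lemma~\ref{lem:monotone}(1) and \eqref{eq:tv} give
\begin{equation}\label{eq:kappa}
\kappa\leqslant1-e^{-sR}\leqslant\min\{1,sR\}.
\end{equation}
This holds for every $s>\delta_G$, so $\delta_G\geqslant\kappa/R>0$. Define
\[
L:=\frac{2sR^2}{\kappa},\qquad\beta:=\frac{\kappa^4e^{-sR}}{256\,s^2R^2}.
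\]

\begin{proposition}\label{prop:drop}
Suppose the $G$--space is CAT(0). If $\gamma_t$ is $(R,\kappa)$--expanding for $H$ and $t+L\leqslant T$, then $\log w(t)-\log w(t+L)\geqslant\beta$.
\end{proposition}

\begin{proof}
Put $x:=\gamma_t$ and $\nu:=\nu_x$. Choose $k\in H$ with $d(x,kx)\leqslant R$ and $\|k\nu-\nu\|\geqslant\kappa$. Let
\[
\epsilon:=\frac{\kappa^3}{64\,s^3R^2},\qquad B:=\{h\in H\mid D_{t,t+L}(h)>\epsilon\}.
\]
Then $R^2/2L=\sqrt{2\epsilon L}=\kappa/4s$. By \eqref{eq:kappa}, we also have $\epsilon\leqslant L$ and $s\epsilon\leqslant1$.

Let $h\notin B$. By Lemma~\ref{lem:monotone}(4), we may apply Lemma~\ref{lem:comparison} with $x':=\gamma_{t+L}$, $y:=hgo$, and $z:=kx$. It gives $d(kx,hgo)\geqslant d(x,hgo)-\kappa/2s$. By Lemma~\ref{lem:monotone}(1), this says that $\nu(h)\geqslant e^{-\kappa/2}(k\nu)(h)$, so
\[
(k\nu)(h)-\nu(h)\leqslant\tfrac\kappa2\,(k\nu)(h).
\]
For $h\in B$ we use only $(k\nu)(h)\leqslant e^{sR}\nu(h)$. Summing, we find
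\[
\kappa\leqslant\|k\nu-\nu\|\leqslant\tfrac\kappa2+e^{sR}\nu(B).
\]
Thus $\nu(B)\geqslant\frac\kappa2e^{-sR}$, and Lemma~\ref{lem:monotone}(2) gives
\[
\log\frac{w(t)}{w(t+L)}\geqslant1-\frac{w(t+L)}{w(t)}\geqslant(1-e^{-s\epsilon})\,\nu(B)\geqslant\frac{s\epsilon}{2}\cdot\frac\kappa2e^{-sR}=\beta .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:explicit}
Let $\X$ be a CAT(0) $G$--space with $\delta:=\delta_G<\infty$, and let $H<G$. Suppose every point of every geodesic $[o,go]$, for $g\in G$, is $(R,\kappa)$--expanding for $H$. Then $\delta>0$ and
\[
\delta_{H\backslash G}\leqslant\delta-\frac{\kappa^5e^{-\delta R}}{512\,\delta^3R^4}.
\]
\end{theorem}

\begin{proof}
Let $s>\delta$ and $g\in\bar G$. Apply Proposition~\ref{prop:drop} at the times $0,L,2L,\dots$. Since $w$ is non-increasing and at least 1, we obtain $\log W_s(g)\geqslant\beta\lfloor|g|/L\rfloor$. By \eqref{eq:kappa}, $s-\beta/L>0$, and by \eqref{eq:regroup}, $\Theta_{\bar G}(s-\beta/L)<\infty$. So $\delta_{H\backslash G}\leqslant s-\beta/L$. Let $s$ decrease to $\delta$.
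\end{proof}

Without quasi-convexity we need to know that most geodesics return to the orbit with positive frequency. This is a standard count, cf.\ \cite{Yan19}. For $g\in G$, with $\gamma$ the geodesic from $o$ to $go$, let $J(g)$ be the set of integers $t\in[0,|g|]$ such that $\gamma_u\in\nbhd{Q}(Go)$ for some $u\in[t,t+1]$.

\begin{lemma}\label{lem:returns}
Let $\X$ be a CAT(0) $G$--space with $\delta_{\Comp_Q}<\delta_G$. Then $\delta_G<\infty$, and for some $\theta>0$ the set $A_\theta:=\{g\mid\#J(g)\leqslant\theta|g|\}$ has $\delta_{A_\theta}<\delta_G$.
\end{lemma}

\begin{proof}
Let $F:=\{f\in G\mid|f|\leqslant2Q+2\}$ and $P:=F(\Comp_Q\cup\{1\})F$. Then $\delta_P=\delta_{\Comp_Q}$. Fix $\sigma$ with $\delta_P<\sigma<\delta_G$, and put $M:=e^{\sigma(2Q+1)}\Theta_P(\sigma)>1$.

Suppose $|g|\geqslant1$. For $t\in J(g)$ choose $v_t\in G$ with $v_to$ within $Q$ of $\gamma_{[t,t+1]}$. Both $0$ and $\lfloor|g|\rfloor$ are in $J(g)$, and for these we choose $1$ and $g$. Let $t<t'$ be consecutive in $J(g)$. If $t'=t+1$ then $v_t^{-1}v_{t'}\in F$. Otherwise, $\gamma$ makes a single excursion out of $\nbhd{Q}(Go)$ that starts in $[t,t+1]$ and ends in $[t',t'+1]$. In both cases $v_t^{-1}v_{t'}\in P$ and $|v_t^{-1}v_{t'}|\leqslant t'-t+2Q+1$.

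So $g$ is a product of $k:=\#J(g)-1$ elements of $P$ whose lengths sum to at most $|g|+(2Q+1)k$. For given $k$, the number of such $g$ with $|g|\leqslant r$ is therefore at most $e^{\sigma r}M^k$. Hence $\delta_G\leqslant\sigma+\log M$ and $\delta_{A_\theta}\leqslant\sigma+\theta\log M$. Take $\theta$ small.
\end{proof}

\begin{theorem}\label{thm:gap}
Let $\X$ be a CAT(0) $G$--space that is quasi-convex or has a complementary growth gap. If no conjugate limit of $H<G$ is amenable, then $\delta_{H\backslash G}<\delta_G$. In particular, $\delta_{G/N}<\delta_G$ for every non-amenable normal subgroup $N$.
\end{theorem}

\begin{proof}
In the quasi-convex case, combine Lemma~\ref{lem:expanding} and Theorem~\ref{thm:explicit}.

In the other case, take $Q$ and $\theta$ as in Lemma~\ref{lem:returns}. By Lemma~\ref{lem:expanding}, all points of $\nbhd{Q+1}(Go)$ are $(R,\kappa)$--expanding for some $R,\kappa$. This includes $\gamma_t$ for $t\in J(g)$. If $g\in\bar G\setminus A_\theta$, then $J(g)\cap[0,|g|-L]$ contains at least $(\theta|g|-L-1)/(L+1)$ times that are pairwise at least $L$ apart. Each of them contributes $\beta$ to $\log W_s(g)$, by Proposition~\ref{prop:drop}. So \eqref{eq:regroup} gives
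\[
\delta_{\bar G\setminus A_\theta}\leqslant\max\Big\{0,\ s-\frac{\theta\beta}{L+1}\Big\}.
\]
As $s$ decreases to $\delta_G>0$, both $\beta$ and $L$ have finite positive limits. Hence $\delta_{\bar G\setminus A_\theta}<\delta_G$. Since $\delta_{A_\theta}<\delta_G$ as well, $\delta_{\bar G}<\delta_G$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\X$ be a cocompact CAT(0) $G$--space, and let $N$ be a normal subgroup of $G$. Then $\delta_{G/N}=\delta_G$ if and only if $N$ is virtually abelian.

Consequently, $G\act\X$ is growth tight if and only if $G$ has no infinite abelian normal subgroup. This is the case if $\X$ is geodesically complete and has no Euclidean factor.
\end{theorem}

\begin{proof}
If $N$ is not virtually abelian, then it is non-amenable by Theorem~\ref{thm:AB}, and Theorem~\ref{thm:gap} applies. If $N$ is virtually abelian, then it is finitely generated and quasi-isometrically embedded. So the number of elements of length at most $r$ in any one coset is bounded by a fixed polynomial in $r$, and $\delta_{G/N}=\delta_G$.

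If $N$ is infinite and virtually abelian, it has a characteristic subgroup isomorphic to $\mathbb{Z}^k$ with $k\geqslant1$, which is normal in $G$. This proves the second statement. By the Flat Torus Theorem, the minimal set of this subgroup is a $G$--invariant, closed convex set that splits off $\mathbb{R}^k$. If $\X$ is geodesically complete, that set is all of $\X$.
\end{proof}

A subgroup is \emph{confined} if the trivial group is not one of its conjugate limits.

\begin{corollary}\label{cor:confined}
Let $\X$ be a cocompact CAT(0) $G$--space, and suppose $G$ has no non-trivial amenable normal subgroup. Then $\delta_{H\backslash G}<\delta_G$ for every confined subgroup $H$.
\end{corollary}

\begin{proof}
We show by a familiar argument, cf.\ \cite{BKKO}, that $H$ has no amenable conjugate limit. Suppose $K$ is one. Every finitely generated subgroup of a conjugate limit of $K$ lies in a conjugate of $K$. So the conjugate limits of $K$ are amenable, hence finitely generated. They form a countable compact $G$--set. A minimal closed invariant subset of it has an isolated point, so is a finite orbit.

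Thus $H$ has an amenable conjugate limit $K'\neq1$ that is normalized by a finite index normal subgroup $G_1$ of $G$. The amenable radical of $G_1$ is normal in $G$, hence trivial. So $K'\cap G_1=1$, and $K'$ centralizes $G_1$. But the centralizer of $G_1$ is a virtually abelian normal subgroup of $G$, so it is trivial.
\end{proof}

\part{Arbitrary Metrics on CAT(0) Groups}\label{part:all}

From now on there are two spaces. Lengths $|g|$ and growth exponents refer to a quasi-convex $G$--space $\Y$, such as a Cayley graph. The group also acts on a CAT(0) space, which serves as an auxiliary tool.

\section{Geometric Density}

Let $\Z$ be a proper CAT(0) space with basepoint $z$. For $\xi\in\partial\Z$ let $b_\xi$ be the Busemann function with $b_\xi(z)=0$. Let $\angle(\xi,\eta)\in[0,\pi]$ be the Tits angle. If $\rho$ is a ray asymptotic to $\eta$, then it follows from \cite[II.9.8]{BH} that
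\begin{equation}\label{eq:slope}
\lim_{t\to\infty}\frac{b_\xi(\rho(t))}{t}=-\cos\angle(\xi,\eta).
\end{equation}

\begin{definition}
An isometric action on a proper CAT(0) space $\Z$ is \emph{dense} if
\begin{itemize}
\item $\Z$ is irreducible, is not a point or a line, and has finite dimensional Tits boundary, and
\item the action is minimal and has no fixed point in $\partial\Z$.
\end{itemize}
\end{definition}

By Theorem~\ref{thm:AB}, a group with a dense action is non-amenable. We use three results from Caprace and Monod \cite{CM}. The first alternative of (3) is due to Balser and Lytchak \cite{BL}.

\begin{theorem}\label{thm:CM}
Let $\Z$ be a proper CAT(0) space with finite dimensional Tits boundary.
\begin{enumerate}
\item \cite[Proposition~1.5, Theorem~1.9]{CM} Suppose $\Isom(\Z)$ acts minimally. Then no proper closed convex subset has boundary $\partial\Z$. Moreover, $\Z=\E\times\Z_1\times\dots\times\Z_m$, where $\E$ is Euclidean and each $\Z_i$ is irreducible and not a point or a line. Isometries preserve this splitting, up to permuting the $\Z_i$.
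\item \cite[Theorem~1.10]{CM} If $G<\Isom(\Z)$ acts densely, then every non-trivial normal subgroup of $G$ acts densely and has trivial centralizer.
\item \cite[Propositions~3.1 and~3.6]{CM} Let $\Delta\neq\emptyset$ be the boundary of a closed convex subset. If the intrinsic circumradius of $\Delta$ is at most $\pi/2$, then the stabilizer of $\Delta$ fixes a point of $\Delta$. Otherwise, there are minimal closed convex sets with boundary $\Delta$. Their union is closed and convex, and it splits as a product $C_1\times C_2$ in which they are the fibers $C_1\times\{c\}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:suspension}
If $N$ acts densely on $\Z$, then there are no points $\xi,p,q\in\partial\Z$ such that $\cos\angle(k\xi,p)+\cos\angle(k\xi,q)=0$ for all $k\in N$.
\end{proposition}

\begin{proof}
Suppose such points exist. Let $\mathcal{C}$ be the family of closed convex sets whose boundary contains $N\xi$. We first show that $\mathcal{C}=\{\Z\}$.

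The set $\Delta:=\bigcap_{C\in\mathcal{C}}\partial C$ is non-empty and $N$--invariant. Let $C_0\in\mathcal{C}$ be the closed convex hull of the rays from $z$ to $N\xi$. For each $C\in\mathcal{C}$ these rays lie in the closed $d(z,C)$--neighborhood of $C$, which is convex and has boundary $\partial C$. Hence $\partial C_0=\Delta$. Since $N$ has no fixed point at infinity, the second alternative of Theorem~\ref{thm:CM}(3) holds. The set $C_1\times C_2$ is $N$--invariant, so it equals $\Z$. As $C_1$ is unbounded and $\Z$ is irreducible, $C_2$ is a point. Thus $\Delta=\partial\Z$, and no proper closed convex set has this boundary. So $\mathcal{C}=\{\Z\}$.

Now let $f:=b_p+b_q$. By \eqref{eq:slope} and the symmetry of the Tits angle, $f$ has asymptotic slope zero along every ray to a point of $N\xi$. Being convex, it is non-increasing along these rays. So every non-empty closed sublevel set of $f$ belongs to $\mathcal{C}$, and $f$ is constant.

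Therefore $b_p$ increases at unit speed along every ray to $q$. It decreases at unit speed along every ray to $p$. So the rays from any point to $p$ and to $q$ form a geodesic line. These lines are pairwise parallel and cover $\Z$, so $\Z$ splits off a line by \cite[II.2.14]{BH}. This is a contradiction.
\end{proof}

\section{A Quasi-invariant Measure}

Let $\Y$ be a $Q$--quasi-convex $G$--space, with $Q\geqslant1$. Put $S:=\{a\in G\mid|a|\leqslant2Q+1\}$, and let $\sigma$ be the shift on $\Omega:=S^{\mathbb{Z}}$. A sequence $\omega=(a_t)$ determines a bi-infinite path $u_t=u_t(\omega)$ in $G$ by $u_0:=1$ and $u_{t+1}:=u_ta_t$.

If $G$ acts by homeomorphisms on a non-empty compact metrizable space $B$, define a homeomorphism of $\Omega\times B$ by
\[
\Phi(\omega,\xi):=(\sigma\omega,a_0^{-1}\xi).
\]
Then $\Phi^t(\omega,\xi)=(\sigma^t\omega,u_t^{-1}\xi)$ for all $t\in\mathbb{Z}$. We let $G$ act on $\Omega\times B$ through the second coordinate only.

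\begin{proposition}\label{prop:measure}
Let $N$ be a normal subgroup of $G$ with minimal section $\bar G$. Let $\ell(g):=d(z,gz)$ be the displacement function of some isometric action of $G$. Suppose that for some $c>0$ the set $A:=\{g\in\bar G\mid\ell(g)\geqslant c|g|\}$ has $\delta_A=\delta_G=:\delta>0$. Then there is a Borel probability measure $\mu$ on $\Omega\times B$ such that:
\begin{enumerate}
\item $\mu$ is $\Phi$--invariant,
\item $k\mu\leqslant e^{\delta(|k|+2Q)}\mu$ for every $k\in N$, and
\item $\int\ell(u_j)\,d\mu\geqslant cj$ for every $j\geqslant1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the notation of Section~\ref{sec:coset} with $H=N$. Let $0<\epsilon<\delta$ and $s:=\delta+\epsilon$. If $W_s(g)\geqslant e^{2\epsilon|g|}$ for all but finitely many $g\in A$, then \eqref{eq:regroup} gives $\Theta_A(\delta-\epsilon)<\infty$, which is false. So we can choose $g\in A$ with
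\[
|g|\geqslant1+1/\epsilon\qquad\text{and}\qquad\log W_s(g)\leqslant2\epsilon|g|.
\]

Let $n:=\lfloor|g|\rfloor$, and let $\gamma$ be a geodesic from $o$ to $go$ in $\nbhd{Q}(Go)$. For integers $0\leqslant t\leqslant n$ choose $v_t\in G$ with $d(v_to,\gamma_t)\leqslant Q$, taking $v_0=1$ and $v_n=g$. Set $v_t:=1$ for $t<0$ and $v_t:=g$ for $t>n$. Then $\omega:=(v_t^{-1}v_{t+1})_t$ lies in $\Omega$. Fix $\xi_0\in B$, and let $\lambda_t$ be the image of $\nu_{\gamma_t}$ under the $N$--equivariant map $h\mapsto h\xi_0$. Writing $\mathbf{1}_\omega$ for a Dirac mass, define
\[
\mu_\epsilon:=\frac1n\sum_{t=0}^{n-1}\mathbf{1}_{\sigma^t\omega}\otimes v_t^{-1}\lambda_t .
\]
Let $\mu$ be a weak-$*$ limit of these measures along a sequence $\epsilon\to0$.

The map $\Phi$ sends the term of index $t$ to $\mathbf{1}_{\sigma^{t+1}\omega}\otimes v_{t+1}^{-1}\lambda_t$. By Lemma~\ref{lem:monotone}(2) and (3),
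\[
\|\Phi\mu_\epsilon-\mu_\epsilon\|\leqslant\frac1n\Big(1+\sum_{t=0}^{n-1}\|\lambda_t-\lambda_{t+1}\|\Big)\leqslant\frac{1+\log W_s(g)}{n}.
\]
This tends to zero with $\epsilon$, which proves (1).

For $k\in N$, the element $v_tkv_t^{-1}$ belongs to $N$ and moves $\gamma_t$ by at most $|k|+2Q$. By Lemma~\ref{lem:monotone}(1),
\[
k\,v_t^{-1}\lambda_t=v_t^{-1}(v_tkv_t^{-1})\lambda_t\leqslant e^{s(|k|+2Q)}\,v_t^{-1}\lambda_t .
\]
So $k\mu_\epsilon\leqslant e^{s(|k|+2Q)}\mu_\epsilon$. Testing against non-negative continuous functions proves (2).

Finally, fix $j$ and suppose $n\geqslant j$. We have $u_j(\sigma^t\omega)=v_t^{-1}v_{t+j}$. Sorting the indices $t$ by their residues modulo $j$ and using the triangle inequality,
\[
\int\ell(u_j)\,d\mu_\epsilon\geqslant\frac1n\sum_{r=0}^{j-1}\ell(v_r^{-1}g)\geqslant\frac jn\Big(c|g|-j\max_{a\in S}\ell(a)\Big).
\]
The integrand is continuous and $n\to\infty$, so (3) follows.
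\end{proof}

\section{Sublinear Displacement}

We recall the multiplicative ergodic theorem of Karlsson and Margulis \cite{KM}, in the case we need. Let $G$ act on a complete CAT(0) space with basepoint $z$, and let $\mathbb{P}$ be an ergodic $\sigma$--invariant probability measure on $\Omega$. Put $\alpha:=\lim_j\frac1j\int d(z,u_jz)\,d\mathbb{P}$. If $\alpha>0$, then for almost every $\omega$ there is a geodesic ray $\rho$ with $d(u_jz,\rho(\alpha j))/j\to0$.

The theorem applies equally to the backward path $u_{-j}$, which is a cocycle over $\sigma^{-1}$. The constant $\alpha$ is the same, because $u_{-j}(\omega)=u_j(\sigma^{-j}\omega)^{-1}$.

\begin{proposition}\label{prop:sublinear}
Let $\Y$ be a quasi-convex $G$--space, and let $N$ be a normal subgroup with minimal section $\bar G$. Suppose $G$ acts isometrically on $\Z$, and the action of $N$ is dense. Then for every $c>0$ the set
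\[
A:=\{g\in\bar G\mid d(z,gz)\geqslant c|g|\}
\]
satisfies $\delta_A<\delta_G$.
\end{proposition}

\begin{proof}
Since $N$ is non-amenable, $\delta_G>0$. Suppose $\delta_A=\delta_G$. Let $\mu$ be the measure given by Proposition~\ref{prop:measure} for $B:=\partial\Z$, with the cone topology.

Consider the continuous function $\varphi(\omega,\xi):=b_\xi(a_0z)$. For all $t\in\mathbb{Z}$,
\[
\varphi\circ\Phi^t(\omega,\xi)=b_\xi(u_{t+1}z)-b_\xi(u_tz).
\]
By Birkhoff's theorem, the forward and backward averages of $\varphi$ converge almost everywhere to the same limit. The sums telescope, so for $\mu$--almost every $(\omega,\xi)$,
\begin{equation}\label{eq:birkhoff}
\lim_{j\to\infty}\frac{b_\xi(u_jz)+b_\xi(u_{-j}z)}{j}=0 .
\end{equation}
By Proposition~\ref{prop:measure}(2), the countable group $N$ preserves the $\mu$--null sets. So for almost every $(\omega,\xi)$, equation \eqref{eq:birkhoff} holds with $\xi$ replaced by $k\xi$, for all $k\in N$ at once.

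The marginal of $\mu$ on $\Omega$ is $\sigma$--invariant. By Proposition~\ref{prop:measure}(3), a positive measure set of its ergodic components have $\alpha>0$. So we can choose $(\omega,\xi)$ as above such that, in addition, $u_jz$ and $u_{-j}z$ sublinearly track two rays at a common speed $\alpha>0$. Let $p,q\in\partial\Z$ be the endpoints of these rays. Busemann functions are $1$--Lipschitz, so \eqref{eq:slope} and \eqref{eq:birkhoff} give
\[
-\alpha\cos\angle(k\xi,p)-\alpha\cos\angle(k\xi,q)=0\qquad\text{for all }k\in N.
\]
This contradicts Proposition~\ref{prop:suspension}.
\end{proof}

The next theorem does not require the CAT(0) action to be cocompact.

\begin{theorem}\label{thm:dense}
Let $\X=\E\times\Z_1\times\dots\times\Z_m$, with $\E$ Euclidean and $m\geqslant1$, be a CAT(0) $G$--space with finite growth exponent, on which $G$ acts factor by factor. Suppose a normal subgroup $N$ acts densely on each $\Z_i$. Then $\delta_{G/N}<\delta_G$ for every quasi-convex $G$--space $\Y$.
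\end{theorem}

\begin{proof}
Let $x=(e,z_1,\dots,z_m)\in\X$, and let $\delta_\X$ be the growth exponent of $G$ with respect to $\X$. All other lengths and exponents refer to $\Y$. As before, $\delta_G>0$. For $c>0$ put
\[
A_c:=\{g\in\bar G\mid d(z_i,gz_i)<c|g|\text{ for all }i\}.
\]
By Proposition~\ref{prop:sublinear}, $\delta_{\bar G\setminus A_c}<\delta_G$.

By quasi-convexity of $\Y$, there is $C$ such that $d(e,ge)\leqslant C|g|+C$ for all $g$. So the points $gx$ with $g\in A_c$ and $|g|\leqslant r$ are covered by $O(r^{\dim\E})$ balls in $\X$ of radius $\sqrt m\,cr+1$. The number of $g\in G$ with $gx$ in one such ball is at most $\#\{g\mid d(x,gx)\leqslant2\sqrt m\,cr+2\}$. Hence $\delta_{A_c}\leqslant2\sqrt m\,c\,\delta_\X$, which is less than $\delta_G$ for small $c$. Therefore $\delta_{G/N}=\delta_{\bar G}<\delta_G$.
\end{proof}

\section{CAT(0) Groups}

Let $G$ be a CAT(0) group. By cocompactness, we can pass to a convex subset and obtain a cocompact CAT(0) $G$--space $\X$ on which the action is minimal. Its Tits boundary is finite dimensional \cite[Theorem~C]{Kle}. By Theorem~\ref{thm:CM}(1),
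\[
\X=\E\times\Z_1\times\dots\times\Z_m .
\]
Let $G_0$ be the finite index normal subgroup that preserves each factor. For finite $F\subset G$, let $Z_G(F)$ be the centralizer of $F$, and let
\[
M(F,R):=\{x\in\X\mid d(x,fx)\leqslant R\text{ for all }f\in F\}.
\]
This set is closed and convex. By the \emph{growth exponent of a space} we mean the exponential growth rate of the number of points of a maximal $1$--separated subset in large balls. It is finite for $\X$ and for its factors.

The following facts are known, cf.\ \cite{Rua,AB,CM2}. We include the short proofs.

\begin{lemma}\label{lem:factors}\
\begin{enumerate}
\item $Z_G(F)$ acts cocompactly on $M(F,R)$.
\item $G_0$ acts densely on each $\Z_i$.
\item Each $\Z_i$ has positive growth exponent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $x_0\in\X$ and $D$ with $\X=\nbhd{D}(Gx_0)$. If $gx_0$ is within $D$ of $M(F,R)$, then each $g^{-1}fg$, for $f\in F$, moves $x_0$ by at most $R+2D$. So there are finitely many possibilities for the tuple $(g^{-1}fg)_{f\in F}$. Hence all such $g$ lie in finitely many cosets $Z_G(F)g_j$.

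(2) A non-empty $G_0$--invariant closed convex set $C\subset\Z_i$ is coarsely dense. The product of $C$ with the other factors then has boundary $\partial\X$, so $C=\Z_i$ by Theorem~\ref{thm:CM}(1). Thus the action is minimal.

Suppose $G_0$ fixes a point of $\partial\Z_i$, and let $F$ be a finite generating set of $G_0$. For large $R$, the set $M(F,R)$ contains a ray in the direction of $\Z_i$. By (1), the center of $G_0$, which has finite index in $Z_G(F)$, has unbounded orbits in $\Z_i$. But a central element has a convex, $G_0$--invariant displacement function on $\Z_i$, which is constant by minimality. Since $\Z_i$ does not split off a line, the element acts trivially \cite[II.6.15]{BH}. This is a contradiction.

(3) If the exponent is zero, then balls in the locally compact group $\Isom(\Z_i)$, defined by displacement of a basepoint, have subexponential Haar measure. They then satisfy the F{\o}lner condition, so $\Isom(\Z_i)$ is amenable. This contradicts (2) and Theorem~\ref{thm:AB}.
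\end{proof}

\begin{theorem}\label{thm:criterion}
Let $G$ be a CAT(0) group that is not virtually abelian, and let $N$ be a normal subgroup. The following are equivalent:
\begin{enumerate}
\item $\delta_{G/N}<\delta_G$ for every quasi-convex $G$--space.
\item $\delta_{G/N}<\delta_G$ for every cocompact $G$--space.
\item $N_0:=N\cap G_0$ acts non-trivially on each $\Z_i$.
\item Some finite subset of $N$ has virtually abelian centralizer in $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $m\geqslant1$, by Bieberbach's theorem. Clearly (1) implies (2).

Assume (3). By Lemma~\ref{lem:factors}(2) and Theorem~\ref{thm:CM}(2), $N_0$ acts densely on each $\Z_i$. A quasi-convex $G$--space is also a quasi-convex $G_0$--space, and passing to finite index subgroups does not change growth exponents. So Theorem~\ref{thm:dense} gives
\[
\delta_{G/N}\leqslant\delta_{G/N_0}=\delta_{G_0/N_0}<\delta_{G_0}=\delta_G,
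\]
which is (1).

Still assuming (3), compactness of the boundaries provides a finite $F\subset N_0$ with no common fixed point in any $\partial\Z_i$. The points of $\Z_i$ that are moved at most $R$ by every element of $F$ form a closed convex set containing no ray, hence a bounded set. So $Z_G(F)\cap G_0$ has bounded orbits in each $\Z_i$. It therefore acts properly on $\E$, and is virtually abelian. This proves (4).

Now assume that (3) fails. We show that (4) and (2) fail. Write $\X=\X'\times\X''$, where $\X''$ is the product of those $\Z_i$ on which $N_0$ acts trivially. This splitting is $G$--invariant. The group $N$ acts on $\X''$ through a finite group, so its fixed set is non-empty, closed, convex, and $G$--invariant. By minimality, $N$ acts trivially on $\X''$. Let $\delta'$ and $\delta''$ be the growth exponents of $\X'$ and $\X''$. By Lemma~\ref{lem:factors}(3), $\delta''>0$.

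For finite $F\subset N$ and large $R$, the set $M(F,R)$ contains a copy of $\X''$. By Lemma~\ref{lem:factors}(1), $Z_G(F)$ is finitely generated and has exponential growth. So (4) fails.

Choose $\Lambda>\delta'/\delta''$, and let $\Y$ be $\X'\times\X''$ with the metric $\Lambda d'+d''$ and basepoint $o=(o',o'')$. This is a cocompact $G$--space. Let $P'\subset\X'$ and $P''\subset\X''$ be maximal $1$--separated sets. Each $go$ is uniformly close to a point of $P'\times P''$, and each such point is close to boundedly many $go$. So $\Theta_G(s)$ is at most a constant times
\[
\sum_{p\in P'}e^{-s\Lambda d'(o',p)}\cdot\sum_{p\in P''}e^{-s\,d''(o'',p)},
\]
and $\delta_G\leqslant\delta''$. On the other hand, for $p\in P''$ choose $g_p\in G$ with $g_po$ uniformly close to $(o',p)$. The coset $g_pN$ determines $g_po''$, so it determines $p$ up to boundedly many choices. Hence $\delta_{G/N}\geqslant\delta''$, and (2) fails.
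\end{proof}

\begin{corollary}\label{cor:irreducible}
Let $G$ be a CAT(0) group that is not virtually abelian. The action of $G$ on every cocompact $G$--space is growth tight if and only if, for each $G$--orbit $I\subset\{1,\dots,m\}$, the action of $G$ on $\prod_{i\in I}\Z_i$ has finite kernel. In that case the action on every quasi-convex $G$--space is growth tight.

This conclusion holds for every group acting properly and cocompactly on a proper, geodesically complete, irreducible CAT(0) space other than a point or a line.
\end{corollary}

\begin{proof}
An infinite kernel is an infinite normal subgroup that violates Theorem~\ref{thm:criterion}(3). Conversely, if $N$ is infinite and $N_0$ acts trivially on $\Z_i$, then $N_0$ acts trivially on all factors in the orbit of $\Z_i$, so that kernel is infinite.

In the last statement the action is minimal and $\X=\Z_1$. The kernel is finite by properness, and $G$ is not virtually abelian by Lemma~\ref{lem:factors}(3).
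\end{proof}

\section{A Lattice in a Product of Trees}\label{sec:example}

The condition in Corollary~\ref{cor:irreducible} can fail for groups that are far from being products. We use the doubling construction of Wise \cite{Wis}. Let $T_n$ be the $n$--regular tree.

Mozes \cite{Moz} constructed a torsion free arithmetic lattice $\Gamma$ in $\mathrm{PGL}_2(\mathbb{Q}_5)\times\mathrm{PGL}_2(\mathbb{Q}_{13})$ that acts simply transitively on the vertices of $T_6\times T_{14}$ and faithfully on each factor. The quotient is a square complex with one vertex, three horizontal loops, and seven vertical loops. The vertical loops generate the stabilizer $V$ of a vertex of $T_6$.

Glue two copies of this complex along the vertical loops. The vertex link of the result is the complete bipartite graph $K_{12,14}$. So $G:=\Gamma*_V\Gamma$ acts simply transitively on the vertices of $T_{12}\times T_{14}$.

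\begin{proposition}
Every non-trivial normal subgroup of $G$ has trivial centralizer, but $G$ is not growth tight with respect to the generating set given by the loops.
\end{proposition}

\begin{proof}
The kernel of $G\act T_{12}$ lies in the vertex stabilizer $V$. It fixes the copy of $T_6$ preserved by one of the factors $\Gamma$, so it is trivial. The first claim now follows from Lemma~\ref{lem:factors}(2) and Theorem~\ref{thm:CM}(2).

The folding map $G\to\Gamma$ sends generators onto generators, and its kernel $N$ is infinite. The Cayley graphs of $G$ and $\Gamma$ are the $1$--skeleta of the two products of trees, so both word metrics are $l^1$ product metrics. Hence
\[
\delta_G=\max\{\log11,\log13\}=\max\{\log5,\log13\}=\delta_{G/N}.\qedhere
\]
\end{proof}

For the CAT(0) metric, the action of this group on $T_{12}\times T_{14}$ is growth tight by Theorem~\ref{thm:main}.

In this example growth tightness fails in a Cayley graph. In general, our proof of Theorem~\ref{thm:criterion} produces only a weighted $l^1$ product.

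\begin{question}
If $N$ fails the conditions of Theorem~\ref{thm:criterion}, is there always a finite generating set for which $\delta_{G/N}=\delta_G$?
\end{question}

Theorem~\ref{thm:main} detects amenability of the kernel. In the presence of a rank 1 isometry, amenability of the quotient is detected by $\delta_N$, see \cite{Cou}.

\begin{question}
Let $\X$ be any cocompact CAT(0) $G$--space. Is $\delta_N=\delta_G$ equivalent to amenability of $G/N$?
\end{question}

\end{document}
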